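\documentclass[10pt]{article}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newcommand{\CP}{\mathbb{C}P}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\db}{\bar\partial}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\ii}{\sqrt{-1}}

\title{Eigenvalue Comparison for Forms and Spinors on K\"ahler Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider compact K\"ahler manifolds whose Calabi curvature operator is bounded
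below by that of the complex projective space. We prove that every eigenvalue of
the Hodge Laplacian, in every bidegree, is at least the corresponding eigenvalue
of the Fubini--Study metric. The same holds for the square of the Dirac operator.
Equality for a single positive eigenvalue, of any index, characterizes the
Fubini--Study metric.
\end{abstract}

\tableofcontents

\section{Introduction}

Let $(M,g)$ be a compact connected K\"ahler manifold of complex dimension $m$ with
holomorphic tangent bundle $T$. Its curvature tensor defines a Hermitian
endomorphism $\cC$ of $\Sym^2T$, the Calabi curvature operator \cite{CV}. For the
Fubini--Study metric of holomorphic sectional curvature $2$ on $\CP^m$ one has
$\cC=2$. Let $\lambda_1^{p,q}\le\lambda_2^{p,q}\le\dots$ be the eigenvalues of the
Hodge Laplacian on $(p,q)$--forms, repeated according to multiplicity. The main
result of this article is the implication
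\[
 \cC\ge2\qquad\Longrightarrow\qquad
 \lambda_i^{p,q}(M)\;\ge\;\lambda_i^{p,q}(\CP^m)\quad\text{for all }i,p,q,
\]
together with its analogue for the Dirac operator (Theorems \ref{forms} and
\ref{spinors}). If equality holds for one positive eigenvalue, then $M$ is
holomorphically isometric to $\CP^m$ (Theorem \ref{rigid}). After rescaling, these
results apply to every K\"ahler metric with positive Calabi operator, in particular
to a $C^2$--neighbourhood of the Fubini--Study metric among K\"ahler metrics.

The classical sharp estimates concern the first eigenvalue. For forms such an
estimate is due to S.~Gallot and D.~Meyer \cite{GM}, who assumed a positive lower
bound on the Riemannian curvature operator; for its equality case see \cite{CKW}.
No K\"ahler metric with $m\ge2$ satisfies that hypothesis. For spinors on K\"ahler
manifolds the sharp estimate is due to K.--D.~Kirchberg \cite{Ki}. Whether a lower
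curvature bound controls the \emph{whole} spectrum, term by term, by that of the
model space is a well known question for functions, see E.~Milman \cite{Mi}. We
answer the corresponding question for forms and spinors in K\"ahler geometry under
the hypothesis above. The earlier bounds for higher eigenvalues on these bundles
that we know of, e.~g.~\cite{Bo}, are not sharp term by term. Functions are included
in our statement, but our claim of novelty concerns forms and spinors.

Positivity of $\cC$ was used by K.~Ogiue and S.~Tachibana \cite{OT} to determine the
harmonic forms, and their vanishing theorem has been extended in \cite{BNPSW} and
\cite{WY}. A lower bound on the Ricci curvature would not be enough for our purpose:
a product of $m\ge2$ spheres has $\lambda_2^{1,1}=0$. We do not know whether a lower
bound on the bisectional curvature suffices in all bidegrees.

The Weitzenb\"ock formula on forms alone says nothing about higher eigenvalues. To
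reach the $k$--th level of the model spectrum we enlarge the bundle by $k-1$
auxiliary summands, as in the prolongation of an overdetermined equation
(cf.~\cite{BCEG}). The enlarged bundle is holomorphic, and the number of its
holomorphic sections does not depend on the metric. Its summands can be weighted so
that the curvature stays non--negative and takes exactly the required value on the
original summand. The $L^2$--method of L.~H\"ormander \cite{Ho} then gives a sharp
Poincar\'e inequality on a subspace of the correct codimension. In the limiting case
a Chern form has to vanish, and this determines the K\"ahler class and the metric.

\section{Tensor Bundles on K\"ahler Manifolds}

We write $\la x,y\ra=g(x,\bar y)$ for the Hermitian product on $T$, and $\{e_i\}$ for
a local unitary frame with dual frame $\{e^i\}$. The metric gives a parallel
isomorphism $\Lambda^{0,1}\cong T$, $\bar e^i\mapsto e_i$, which we use throughout.
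Thus $(0,q)$--forms with values in a bundle $F$ are sections of $\Lambda^qT\otimes F$.
Contraction with $e^i$ on $\Lambda^\bullet T$ is denoted by $\iota_i$. The
$L^2$--product and its norm are written $(\,,)$ and $\|\cdot\|$.

\subsection{Preliminaries on $\mathbf{U}(m)$--Representations}

Let $\mu=(\mu_1\ge\dots\ge\mu_m)$ be real numbers with integral differences, and put
$|\mu|=\sum\mu_i$. Let $V_\mu$ be the irreducible unitary representation of
$\mathfrak u(m)$ with highest weight $\mu$. In this subsection $T$ stands for the
defining representation, with weights $\varepsilon_1,\dots,\varepsilon_m$, and
$E_{ik}\in\mathfrak{gl}(T)$ is the matrix unit sending $e_k$ to $e_i$. By Pieri's rule
\[
 T\otimes V_\mu\;=\;\bigoplus_i V_{\mu+\varepsilon_i},
\]
where $i=1$ or $\mu_{i-1}>\mu_i$. The Hermitian operator
$\Omega(e_i\otimes f)=\sum_ke_k\otimes E_{ik}f$ is half a difference of Casimir
operators. As the Casimir operator of $V_\mu$ is $\sum_i\mu_i(\mu_i+m+1-2i)$, we have
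\begin{equation}\label{omega}
 \Omega\;=\;\mu_i+1-i\qquad\text{on }V_{\mu+\varepsilon_i}.
\end{equation}

Fix $\mu$ and put $V_j:=V_{\mu+j\varepsilon_1}$ for $j\ge0$. We regard $V_{j+1}$ as a
subspace of $T\otimes V_j$ with the induced Hermitian product, and write $\Pi$ for the
orthogonal projection onto it. For $j\ge1$ we have
$T\otimes V_j\subset T\otimes T\otimes V_{j-1}$. Let $\tau$ interchange the two
factors $T$.

\begin{Lemma}\label{swap}
Let $j\ge1$ and $v\in T\otimes V_j$. Then $\la\tau v,v\ra\le|\Pi v|^2$. Moreover,
$\tau v=v$ if and only if $v\in V_{j+1}$.
\end{Lemma}

\begin{proof}
We use the relation underlying Young's orthogonal form, cf.~\cite{OV}. Let $X$ be the
operator $\Omega$ on the last two factors of $T\otimes T\otimes V_{j-1}$, and let $Y$
be the operator $\Omega$ of $T\otimes(T\otimes V_{j-1})$. Then $Y=\tau+\tau X\tau$, so
$\tau Y=1+X\tau$. On $T\otimes V_j$ the operator $X$ is the scalar $x=\mu_1+j-1$. If
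$v,v'\in T\otimes V_j$ and $Yv=yv$, it follows that
\[
 (y-x)\,\la\tau v,v'\ra\;=\;\la v,v'\ra .
\]
On $V_{j+1}$ we have $y-x=1$. On the other summands $y=\mu_i+1-i$ with $i\ge2$, so
$y-x<0$. The compression of $\tau$ to $T\otimes V_j$ is therefore $1$ on $V_{j+1}$ and
negative on its complement. Since $\tau$ is unitary, both claims follow.
\end{proof}

\subsection{The Curvature Tensor}

Our convention is $R(x,\bar y)=[\nabla_x,\nabla_{\bar y}]-\nabla_{[x,\bar y]}$, and
$\Ric(x,\bar y)=\tr_TR(x,\bar y)$. The Calabi operator is
\[
 \cC(x\otimes z)\;=\;\sum_ke_k\otimes R(x,\bar e_k)z .
\]
By the K\"ahler symmetries it is Hermitian, preserves $\Sym^2T$ and vanishes on
$\Lambda^2T$. We split
\begin{equation}\label{split}
 R\;=\;R_0+W,\qquad R_0(x,\bar y)z\;=\;\la x,y\ra z+\la z,y\ra x .
\end{equation}
Here $R_0$ is the curvature tensor of $\CP^m$. Its Ricci curvature is $m+1$ and its
Calabi operator is $1+\tau$.

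\emph{From now on we assume that $\cC\ge2$ on $\Sym^2T$.} Equivalently, the Calabi
operator $\cW$ of $W$ is non--negative. At each point there are then complex
symmetric bilinear forms $\sigma_a\in\Sym^2T^*$ with
\begin{equation}\label{sigma}
 \la W(e_i,\bar e_k)e_j,e_l\ra\;=\;\sum_a\sigma_a(e_i,e_j)\,\overline{\sigma_a(e_k,e_l)} .
\end{equation}
In particular the Ricci tensor of $W$ satisfies
\begin{equation}\label{ricw}
 \Ric_W(x,\bar x)\;=\;\sum_{a,j}|\sigma_a(x,e_j)|^2\;\ge\;0 .
\end{equation}
We call $W$ \emph{degenerate} at a point if every linear combination of the
$\sigma_a$ has determinant zero there.

The bisectional curvature $\la\cC(x\otimes z),x\otimes z\ra$ is positive. By the
theorem of S.~Mori \cite{Mo} and Y.--T.~Siu and S.--T.~Yau \cite{SY}, a compact
connected K\"ahler manifold of positive bisectional curvature is biholomorphic to
$\CP^m$. We may thus regard $g$ as a K\"ahler metric on $\CP^m$. The same complex
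manifold with the Fubini--Study metric will be called the \emph{model}.

\subsection{Associated Bundles}

The metric $g$ induces a Hermitian metric on $\det T\cong\cO(m+1)$, and hence on all
line bundles $\cO(\ell)$. If $(m+1)\mu_m$ is an integer, the representation $V_\mu$
defines a parallel holomorphic subbundle
\begin{equation}\label{embed}
 V_\mu\;\subset\;T^{\otimes N}\otimes\cO\big((m+1)\mu_m\big),\qquad N=|\mu|-m\mu_m .
\end{equation}
Its curvature is given by the action of $R(x,\bar y)\in\mathfrak{gl}(T)$. As a
holomorphic bundle it is a Schur functor of $T$ twisted by a line bundle. Therefore
$h^0(V_\mu)=\dim H^0(M,V_\mu)$ does not depend on $g$. We call such a weight
\emph{admissible} if
\[
 \mu_1>0\qquad\text{and}\qquad\mu_m\ge-1 .
\]
If $\mu$ is admissible, so are all $\mu+j\varepsilon_1$.

For a Hermitian holomorphic bundle $F$ with Chern connection $\nabla$ put
\[
 D:\;\Gamma(F)\longrightarrow\Gamma(T\otimes F),\qquad
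 Df=\sum_ke_k\otimes\nabla_{\bar e_k}f .
\]
This is the operator $\db$ on sections. Since $T\otimes F$ is again Hermitian
holomorphic, $D$ can be iterated. Define
\[
 Z:=\{u\in\Gamma(V_0)\;|\;Du\in\Gamma(V_1)\},\qquad
 K_k:=\{u\in Z\;|\;D^ku=0\},
\]
so that $K_0=0$.

\begin{Lemma}\label{iterate}
If $u\in Z$, then $D^ju\in\Gamma(V_j)$ for all $j$.
\end{Lemma}

\begin{proof}
Suppose that $D^ju\in\Gamma(V_j)$ for some $j\ge1$. Then $D^{j+1}u$ is a section of
$T\otimes V_j$. It is $\tau$--invariant because the curvature has no $(0,2)$--part.
Now apply Lemma \ref{swap}.
\end{proof}

\section{Weitzenb\"ock Formulas}

Let $\square=\db\db^*+\db^*\db$. We recall the Bochner--Kodaira formula, see
e.~g.~\cite{Si}. For a Hermitian holomorphic bundle $F$ on a compact K\"ahler manifold
and $u\in\Gamma(\Lambda^qT\otimes F)$ it reads
\begin{equation}\label{BK}
 \|\db u\|^2+\|\db^*u\|^2\;=\;\|Du\|^2+
 \int_M\sum_{i,k}\big\la\big(R^F(e_i,\bar e_k)+\Ric(e_i,\bar e_k)\big)\iota_iu,\;\iota_ku\big\ra .
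\end{equation}
Here $\iota_i$ acts only on $\Lambda^qT$, and $R^F$ acts only on $F$. For $q=1$ we write
the integrand as $\la B_Fu,u\ra$, with a Hermitian endomorphism $B_F$ of $T\otimes F$.

For an admissible weight $\mu$ we introduce the numbers
\begin{equation}\label{levels}
 c_j:=|\mu|+\mu_1+m+1+2j,\qquad
 a_k:=c_0+\dots+c_{k-1}=k\,(k+|\mu|+\mu_1+m).
\end{equation}
Since $|\mu|\ge-m$, the $c_j$ are positive, and $0=a_0<a_1<\dots$ tends to infinity.

\begin{Lemma}\label{B}
If $\mu$ is admissible, then $B_{V_j}$ is positive definite and $B_{V_j}\ge c_j\Pi$.
On the model, $B_{V_j}=c_j$ on $V_{j+1}$.
\end{Lemma}

\begin{proof}
Replacing $\mu$ by $\mu+j\varepsilon_1$ we may assume $j=0$. The operator $B_{V_\mu}$ is
linear in $R=R_0+W$. By \eqref{embed}, the contribution of $W$ is the restriction of
\[
 (1+\mu_m)\,\Ric_W\otimes\id\;+\;\sum_{l=1}^N\cW_{0l},
\]
where $\cW_{0l}$ acts on the first factor of $T\otimes T^{\otimes N}$ and on the
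$l$--th factor of $T^{\otimes N}$. Every term is non--negative.

Since $R_0(e_i,\bar e_k)=\delta_{ik}\,\id+E_{ik}$, the contribution of $R_0$ is
$|\mu|+\Omega+m+1$. By \eqref{omega} its value on $V_{\mu+\varepsilon_i}$ is
\[
 \sum_l(\mu_l+1)\;+\;(\mu_i+1)\;-\;(i-1).
\]
For $i=1$ this is $c_0$. If a summand with $i\ge2$ occurs, then $\mu_l\ge\mu_i+1\ge0$
for all $l<i$. Together with $\mu_1>0$ and $\mu_m\ge-1$ this gives
$\sum_l(\mu_l+1)>i-1$, so the value is positive.
\end{proof}

We will use two families of admissible weights. To each member we attach a number
$b>0$.
\begin{itemize}
\item[(F)] $V_0\subset\Lambda^qT\otimes\Lambda^rT^*$ is the bundle of primitive
 $(r,q)$--forms, where $0\le r<q$ and $r+q\le m$. Here
 \[
  \mu=(1^q,0^{m-q-r},(-1)^r),\qquad b=q(m+1-r),\qquad b+a_k=(k+q)(k+m+1-r).
 \]
\item[(L)] $V_0=\Lambda^qT\otimes\cO(\ell)$, where $1\le q\le m$ and $\ell\ge-m$. Here
 \[
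  \mu=(1^q,0^{m-q})+\tfrac{\ell}{m+1}(1^m),\qquad b=q(m+1+\ell),\qquad
  b+a_k=(k+q)(k+m+1+\ell).
 \]
\end{itemize}
In both cases $\square$ preserves $\Gamma(V_0)$. We denote the Lefschetz operator by $L$
and its adjoint by $\Lambda$, and recall the K\"ahler identities
\begin{equation}\label{KI}
 [\db^*,L]=\ii\,\partial,\qquad[\partial^*,L]=-\ii\,\db,\qquad
 [\Lambda,\db]=-\ii\,\partial^* .
\end{equation}
Up to a factor of modulus one, $\Lambda$ is the natural contraction on
$\Lambda^qT\otimes\Lambda^rT^*$.

\begin{Lemma}\label{closed}
In the cases {\rm(F)} and {\rm(L)}, $Z$ is the space of $\db$--closed sections of $V_0$.
\end{Lemma}

\begin{proof}
The form $\db u$ is the image of $Du$ under exterior multiplication
$T\otimes\Lambda^qT\to\Lambda^{q+1}T$. This map annihilates the highest weight vector
of $V_1$, so the elements of $Z$ are closed. In case (L) its kernel is exactly $V_1$.

In case (F) the complement of $V_1$ in $T\otimes V_0$ has at most two summands. If
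$r+q<m$, there is a copy of the primitive $(r,q+1)$--forms, and the corresponding
component of $Du$ is a non--zero multiple of the primitive part of $\db u$. If $r\ge1$,
there is a copy of the primitive $(r-1,q)$--forms, and the corresponding component is a
non--zero multiple of $\partial^*u$. If $u$ is primitive and $\db u=0$, then
$\partial^*u=0$ by \eqref{KI}. Hence both components vanish.
\end{proof}

\begin{Proposition}\label{base}
In the cases {\rm(F)} and {\rm(L)}, every $u\in\Gamma(V_0)$ satisfies
\[
 (\square u,u)\;=\;\|Du\|^2+b\,\|u\|^2+\int_Mw(u),
\]
where $w$ is a non--negative Hermitian form on $V_0$ that depends linearly on $W$. If
$w(u)=0$ at a point where $u\ne0$, then $W$ is degenerate at that point.
\end{Proposition}

\begin{proof}
Insert \eqref{split} into \eqref{BK}, and let $w$ be the contribution of $W$.

In case (L) we have $R^F+\Ric=\frac{m+1+\ell}{m+1}\,\Ric$. Thus $R_0$ contributes
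$q(m+1+\ell)|u|^2$, and $w\ge0$ by \eqref{ricw}. If $w(u)=0$ and $u\ne0$, then $\Ric_W$
has a null vector. By \eqref{ricw} this vector lies in the kernel of every $\sigma_a$.

In case (F) we take $F=\Lambda^rT^*$. On this bundle $R_0(e_i,\bar e_k)$ acts as
$-r\delta_{ik}-e^k\wedge e_i\lrcorner$. The contribution of $R_0$ is therefore
$q(m+1-r)|u|^2-|\Lambda u|^2=b|u|^2$. To compute $w$ we use
$F\otimes\det T=\Lambda^{m-r}T$. After choosing a unit vector in $\det T$, we may regard
$u$ at a given point as an element of $\Lambda^qT\otimes\Lambda^{m-r}T$. Then
\eqref{sigma} gives
\[
 w(u)=\sum_a|\sigma_a\lrcorner\,u|^2,\qquad
 \sigma\lrcorner\,u:=\sum_{i,j}\sigma(e_i,e_j)\,(\iota_i\otimes\iota_j)\,u .
\]
If $w(u)=0$, then $\sigma\lrcorner\,u=0$ for every $\sigma$ in the span of the $\sigma_a$.
A non--degenerate $\sigma$ identifies $T$ with $T^*$ in the second factor and turns
$\sigma\lrcorner$ into the Lefschetz contraction on forms of degree $q+m-r$. This
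contraction is injective, because $q+m-r>m$. So if $u\ne0$, no such $\sigma$ lies in
the span.
\end{proof}

\section{The Prolonged Connection}

Let $\mu$ be admissible and $k\ge1$. We consider the bundle
\[
 \cJ_k\;:=\;V_0\oplus V_1\oplus\dots\oplus V_{k-1}.
\]
Define $A_i:V_{j+1}\to V_j$ by $s=\sum_ie_i\otimes A_is$, and let $A_i=0$ on $V_0$. The
tensor $A$ is parallel, and the $A_i$ commute by Lemma \ref{swap}. Hence the operators
$\nabla_{\bar e_i}-A_i$ define a holomorphic structure on $\cJ_k$. In components,
\begin{equation}\label{dbar}
 \db(s_0,\dots,s_{k-1})\;=\;(Ds_0-s_1,\;\dots,\;Ds_{k-2}-s_{k-1},\;Ds_{k-1}).
\end{equation}
By Lemma \ref{iterate}, the map $u\mapsto(u,Du,\dots,D^{k-1}u)$ is an isomorphism from
$K_k$ onto $H^0(M,\cJ_k)$.

\begin{Lemma}\label{dimension}
We have $\dim K_k=\sum_{j<k}h^0(V_j)$. In particular, this number does not depend on $g$.
\end{Lemma}

\begin{proof}
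Since $B_{V_j}$ is positive definite, \eqref{BK} gives $H^1(M,V_j)=0$. The exact
sequences of holomorphic bundles $0\to\cJ_j\to\cJ_{j+1}\to V_j\to0$ show by induction
that $H^1(M,\cJ_j)=0$ and $h^0(\cJ_{j+1})=h^0(\cJ_j)+h^0(V_j)$.
\end{proof}

We are free to rescale the metric on each summand of $\cJ_k$. Given positive numbers
$t_1,\dots,t_{k-1}$, put $\rho_0=1$, $\rho_j=\rho_{j-1}/t_j$ and
\[
 \la s,s'\ra_\rho\;:=\;\sum_j\rho_j\,\la s_j,s'_j\ra .
\]
With the convention $t_k=0$, the adjoint of $A_i$ is $A_i^*f=t_{j+1}\Pi(e_i\otimes f)$ for
$f\in V_j$. The Chern connection of $\cJ_k$ is given by $\nabla_{\bar e_i}-A_i$ and
$\nabla_{e_i}+A_i^*$. As $A$ is parallel, its curvature is
\begin{equation}\label{curvJ}
 R^{\cJ_k}(e_i,\bar e_l)\;=\;R(e_i,\bar e_l)+A_lA_i^*-A_i^*A_l .
\end{equation}
It preserves each summand $V_j$.

\begin{Proposition}\label{curvature}
Choose $t_j=a_k-a_j$. Then every $v=(v_0,\dots,v_{k-1})\in T\otimes\cJ_k$ satisfies
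\[
 \la B_{\cJ_k}v,v\ra_\rho\;\ge\;a_k\,|\Pi v_0|^2 .
\]
\end{Proposition}

\begin{proof}
The summands can be treated separately. Let $v=\sum_ie_i\otimes f_i\in T\otimes V_j$. Then
\[
 \sum_{i,l}\la A_lA_i^*f_i,f_l\ra=t_{j+1}|\Pi v|^2,\qquad
 \sum_{i,l}\la A_i^*A_lf_i,f_l\ra=t_j\sum_{i,l}\la A_lf_i,A_if_l\ra=t_j\la\tau v,v\ra,
\]
where the second expression is absent for $j=0$. For $j\ge1$, Lemmas \ref{swap} and
\ref{B} give
\[
 \rho_j^{-1}\la B_{\cJ_k}v,v\ra_\rho
 \;=\;\la B_{V_j}v,v\ra+t_{j+1}|\Pi v|^2-t_j\la\tau v,v\ra
 \;\ge\;(c_j+t_{j+1}-t_j)\,|\Pi v|^2\;=\;0 .
\]
For $j=0$ the lower bound is $(c_0+t_1)|\Pi v|^2=a_k|\Pi v|^2$.
\end{proof}

This yields the central estimate.

\begin{Proposition}\label{poincare}
Let $\mu$ be admissible and $k\ge0$. If $u\in Z$ is $L^2$--orthogonal to $K_k$, then
\[
 \|Du\|^2\;\ge\;a_k\,\|u\|^2 .
\]
\end{Proposition}

\begin{proof}
For $k=0$ there is nothing to prove. For $k\ge1$ give $\cJ_k$ the metric of Proposition
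\ref{curvature}. The section $s=(u,0,\dots,0)$ is orthogonal to $H^0(M,\cJ_k)$. By Hodge
theory $s=\db^*v$ for a smooth $\db$--exact form $v\in\Gamma(T\otimes\cJ_k)$. Formula
\eqref{BK} for $F=\cJ_k$ gives
\[
 \|u\|^2\;=\;\|\db^*v\|_\rho^2\;\ge\;\int_M\la B_{\cJ_k}v,v\ra_\rho\;\ge\;a_k\|\Pi v_0\|^2 .
\]
By \eqref{dbar} we have $\db s=(Du,0,\dots,0)$, and $Du$ is a section of $V_1$. Hence
\[
 \|u\|^2\;=\;(\db s,v)_\rho\;=\;(Du,\Pi v_0)\;\le\;a_k^{-1/2}\,\|Du\|\,\|u\| . \qedhere
\]
\end{proof}

On the model the spaces $K_k$ consist of the eigensections below the level $a_k$:

\begin{Lemma}\label{model}
On the model, $K_k$ is spanned by eigensections of $D^*D$ with eigenvalues in
$\{a_0,\dots,a_{k-1}\}$.
\end{Lemma}

\begin{proof}
The $V_j$ are irreducible homogeneous bundles for $\mathbf{SU}(m+1)$, and $D$ is
equivariant. The branching from $\mathbf{SU}(m+1)$ to
$\mathbf S(\mathbf U(m)\times\mathbf U(1))$ is multiplicity free. By Frobenius
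reciprocity, each irreducible representation occurs at most once in $\Gamma(V_j)$.

Let $U\subset K_k$ be an irreducible submodule, and let $n<k$ be maximal with $D^nU\ne0$.
For $j\le n$ the operator $D^*D$ acts on $D^jU\subset\Gamma(V_j)$ by a scalar $\beta_j$,
and $\beta_n=0$. For $j<n$ and $0\ne u\in U$ we apply \eqref{BK} to the $\db$--exact
$V_j$--valued form $v=D^{j+1}u\ne0$. By Lemma \ref{B},
\[
 \beta_j\|v\|^2\;=\;\|D^*v\|^2\;=\;\|Dv\|^2+c_j\|v\|^2\;=\;(\beta_{j+1}+c_j)\|v\|^2 .
\]
Hence $\beta_0=a_n$.
\end{proof}

In the cases (F) and (L), let $Z(\lambda)$ be the span of the eigensections of $\square$
in $Z$ with eigenvalue at most $\lambda$, and let $N(\lambda)=\dim Z(\lambda)$. We write
$N^0(\lambda)$ for the same function on the model.

\begin{Corollary}\label{count}
In the cases {\rm(F)} and {\rm(L)} we have $N(\lambda)\le N^0(\lambda)$ for all $\lambda$.
Moreover, $N^0(\lambda)=0$ for $\lambda<b$, and
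\[
 N^0(\lambda)=\dim K_k\qquad\text{for}\quad b+a_{k-1}\le\lambda<b+a_k .
\]
\end{Corollary}

\begin{proof}
Let $\lambda<b+a_k$ with $k\ge0$. By Propositions \ref{base} and \ref{poincare}, no
non--zero element of $Z(\lambda)$ is orthogonal to $K_k$. Thus $N(\lambda)\le\dim K_k$,
and the same holds for $N^0$. On the model $\square=D^*D+b$ by Proposition \ref{base}. So
Lemma \ref{model} gives $N^0(\lambda)\ge\dim K_k$ for $k\ge1$ and $\lambda\ge b+a_{k-1}$.
By Lemma \ref{dimension}, $\dim K_k$ is the same for both metrics.
\end{proof}

On the model, the eigenvalues of $\square$ on $Z$ are therefore the numbers $b+a_k$, with
multiplicities $h^0(V_k)$, which may be zero. The spectra of $\CP^m$ on forms and spinors
were first computed in \cite{IT} and \cite{CFG}.

\section{The Comparison Theorems}

It remains to express the full spectra through the families (F) and (L). The
coefficients in these expressions have to be non--negative and independent of the metric.

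\subsection{Differential Forms}

On scalar valued forms the Hodge Laplacian is $2\square$. For $\lambda>0$ let
$E_\lambda=\bigoplus E_\lambda^{p,q}$ be the $\lambda$--eigenspace of $\square$, and put
\[
 G_\lambda^{r,s}\;:=\;\{\psi\in E_\lambda^{r,s}\;|\;
 \partial^*\psi=0,\;\db^*\psi=0,\;\Lambda\psi=0\}.
\]
The following consequence of the K\"ahler identities is standard, and we include a proof.

\begin{Lemma}\label{multiplet}
We have
\[
 \sum_{p,q}\dim E_\lambda^{p,q}\,x^py^q\;=\;(1+x)(1+y)
 \sum_{r+s\le m-1}\dim G_\lambda^{r,s}\;x^ry^s\sum_{n=0}^{m-1-r-s}(xy)^n .
\]
Furthermore $\dim G_\lambda^{r,s}=\dim G_\lambda^{s,r}$, and $\db$ maps $G_\lambda^{r,s}$
isomorphically onto the space of primitive $\db$--closed forms in $E_\lambda^{r,s+1}$.
\end{Lemma}

\begin{proof}
On $E_\lambda$ we have $\{\partial,\partial^*\}=\{\db,\db^*\}=\lambda$, and all other
anticommutators of these four operators vanish. With $C=\ker\partial^*\cap\ker\db^*$ it
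follows that
\[
 E_\lambda\;=\;C\oplus\partial C\oplus\db C\oplus\partial\db C,
\]
each summand being isomorphic to $C$.

Put $L_1=-\ii\,\lambda^{-1}\partial\db$ and $L'=L-L_1$, with adjoints $\Lambda_1$ and
$\Lambda'$. By \eqref{KI}, $L'$ and $\Lambda'$ commute with the four operators, and hence
with $L_1$ and $\Lambda_1$. On $C$ we have $\Lambda_1=0$ and $[L_1,\Lambda_1]=-1$. On the
forms of degree $d$ in $C$ this gives $\Lambda'=\Lambda$ and $[L',\Lambda']=d-(m-1)$. So
$C$ is an $\mathfrak{sl}_2$--module whose lowest weight spaces are the $G_\lambda^{r,s}$.
It is the direct sum of the isomorphic copies $(L')^nG_\lambda^{r,s}$ with
$0\le n\le m-1-r-s$. This proves the formula.

Complex conjugation gives the symmetry in $r$ and $s$. If $\psi\in G_\lambda^{r,s}$, then
$\db\psi$ is primitive by \eqref{KI}. Conversely, if $u\in E_\lambda^{r,s+1}$ is primitive
and $\db$--closed, then $\partial^*u=0$. Hence $\lambda^{-1}\db^*u$ lies in
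$G_\lambda^{r,s}$, and this defines the inverse map.
\end{proof}

\begin{Theorem}\label{forms}
Let $(M,g)$ be a compact connected K\"ahler manifold of complex dimension $m$ with
$\cC\ge2$ on $\Sym^2T$. Then
\[
 \lambda_i^{p,q}(M)\;\ge\;\lambda_i^{p,q}(\CP^m)
\]
for all $0\le p,q\le m$ and all $i\ge1$. The same comparison holds for the Hodge Laplacian
on forms of each degree $0\le d\le2m$.
\end{Theorem}

\begin{proof}
Let $N_{r,s}$ be the function $N$ of the family (F) for primitive $(r,s+1)$--forms, where
$r\le s$ and $r+s\le m-1$. The Hodge numbers of $M$ are those of $\CP^m$. By Lemmas
\ref{closed} and \ref{multiplet}, for $\lambda\ge0$ the number of eigenvalues of $\square$
on $(p,q)$--forms not exceeding $\lambda$ is
\begin{equation}\label{sum}
 \delta_{pq}\;+\;\sum_{r\le s}n^{p,q}_{r,s}\,N_{r,s}(\lambda).
\end{equation}
The coefficients are non--negative integers that depend only on $m,p,q,r,s$. By Corollary
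\ref{count} this number is at most its value on the model, which is the first claim.
Summing over $p+q=d$ gives the second.
\end{proof}

\subsection{Spinors and Twisted Dolbeault Operators}

\begin{Theorem}\label{spinors}
Let $(M,g)$ be as in Theorem \ref{forms}, and give $\cO(\ell)$ the metric induced by $g$.
For all $\ell\in\mathbb Z$, $0\le q\le m$ and $i\ge1$, the $i$--th eigenvalue of $\square$
on $(0,q)$--forms with values in $\cO(\ell)$ is at least its value on $\CP^m$. If $m$ is
odd, the Dirac operator $\mathcal D$ satisfies
\[
 \lambda_i(\mathcal D^2,M)\;\ge\;\lambda_i(\mathcal D^2,\CP^m)\qquad\text{for all }i\ge1 .
\]
\end{Theorem}

\begin{proof}
The conjugate linear Hodge star of Serre duality intertwines the operators $\square$ for
$(q,\ell)$ and for $(m-q,-m-1-\ell)$. We may thus assume $\ell\ge-m$. The kernel has
dimension $\dim H^q(\CP^m,\cO(\ell))$, whatever the metric. For a positive eigenvalue, the
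eigenspace in degree $q$ is the sum of its closed and its coclosed part. The operator $\db$
maps the coclosed part isomorphically onto the closed part in degree $q+1$, and the closed
part in degree $0$ is zero. The counting function is therefore a constant plus at most two
functions $N$ of the family (L), and Corollary \ref{count} applies.

For odd $m$ the spinor bundle is $\bigoplus_q\Lambda^{0,q}\otimes\cO(-\frac{m+1}2)$, and
$\mathcal D^2=2\square$, see \cite{Hi}. Summing over $q$ proves the last claim.
\end{proof}

\section{The Limiting Case}

Equality in one of the estimates will only show that $W$ is degenerate. On $\CP^m$ this is
already enough, for a topological reason.

\begin{Proposition}\label{chern}
If $W$ is degenerate on a dense subset of $M$, then $W=0$.
\end{Proposition}

\begin{proof}
Regard $W$ as an $m\times m$ matrix of $(1,1)$--forms. By \eqref{sigma} its entries are
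\[
 W_{jl}=\sum_a\theta_{a,j}\wedge\bar\theta_{a,l},\qquad
 \theta_{a,j}=\sum_i\sigma_a(e_i,e_j)\,e^i .
\]
We expand its determinant into squares, as in P.~Griffiths' treatment of Chern forms
\cite{Gr}:
\[
 \det W=\pm\frac1{m!}\sum_{a_1,\dots,a_m}\Psi_{a_1\dots a_m}\wedge\overline{\Psi}_{a_1\dots a_m},
 \qquad
 \Psi_{a_1\dots a_m}=\sum_{\pi\in S_m}\mathrm{sgn}(\pi)\;
 \theta_{a_1,\pi(1)}\wedge\dots\wedge\theta_{a_m,\pi(m)} .
\]
The coefficient of $e^1\wedge\dots\wedge e^m$ in $\Psi_{a_1\dots a_m}$ equals the coefficient
of $z_1\cdots z_m$ in $\det(z_1\sigma_{a_1}+\dots+z_m\sigma_{a_m})$. It vanishes wherever $W$
is degenerate. By continuity $\det W=0$ on $M$.

To find the cohomology class of $\det W$ we use the extension of $T$ by $\cO$ defined by the
K\"ahler class, cf.~\cite{At}. This is the bundle $\mathcal E=\mathbb C\oplus T$ obtained
from the construction of $\cJ_2$ with $\mu=0$ and $t_1=1$. Formula \eqref{curvJ} does not
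require admissibility, and it gives
\[
 R^{\mathcal E}(x,\bar y)\;=\;\la x,y\ra\,\id\;+\;\big(0\oplus W(x,\bar y)\big).
\]
Let $h\in H^2(M;\mathbb R)$ be the hyperplane class, and let $\kappa$ be the class of the
closed form $\frac{\ii}{2\pi}\sum_ie^i\wedge\bar e^i$. The bundle $\mathcal E$ has rank $m+1$
and total Chern class $c(T)=(1+h)^{m+1}$. Subtracting the scalar part of the curvature shifts
each Chern root by $-\kappa$. By Chern--Weil theory,
\[
 \Big[\det\Big(\id+\tfrac{\ii}{2\pi}\,W\Big)\Big]\;=\;(1+h-\kappa)^{m+1}.
\]
In top degree we obtain $(m+1)(h-\kappa)^m=0$. As $\kappa$ is a real multiple of $h$, this
means $\kappa=h$. In degree two it now follows that the form $\ii\,\tr\,W$ is exact. It is
semipositive by \eqref{ricw}. Integrating it against the $(m-1)$--st power of the K\"ahler
form shows that it vanishes. By \eqref{ricw} all $\sigma_a$ are zero.
\end{proof}

\begin{Theorem}\label{rigid}
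Suppose that equality holds for one positive eigenvalue in Theorem \ref{forms} or in Theorem
\ref{spinors}. Then $(M,g)$ is holomorphically isometric to $\CP^m$ with the Fubini--Study
metric of holomorphic sectional curvature $2$.
\end{Theorem}

\begin{proof}
Let $\lambda>0$ be the common value of the $i$--th eigenvalue of $\square$. Then $M$ has at
least $i$ eigenvalues $\le\lambda$, while the model has fewer than $i$ eigenvalues
$<\lambda$. By \eqref{sum} and its analogue in the proof of Theorem \ref{spinors}, there is
a member of (F) or (L) with
\[
 N(\lambda)\;>\;\lim_{\lambda'\uparrow\lambda}N^0(\lambda').
\]
Since $N\le N^0$, the function $N^0$ jumps at $\lambda$. By Corollary \ref{count},
$\lambda=b+a_k$ for some $k\ge0$, and the limit equals $\dim K_k$. Hence there is a non--zero
$u\in Z(\lambda)$ orthogonal to $K_k$. Propositions \ref{base} and \ref{poincare} give
\[
 \lambda\|u\|^2\;\ge\;(\square u,u)\;\ge\;\lambda\|u\|^2+\int_Mw(u).
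\]
Thus $w(u)=0$ everywhere. Moreover $\square u=\lambda u$, since $u$ is a sum of
eigensections with eigenvalues at most $\lambda$.

By the unique continuation theorem of N.~Aronszajn \cite{Ar}, a non--zero eigensection of a
Laplace type operator on a connected manifold cannot vanish on a non--empty open set. So
Proposition \ref{base} shows that $W$ is degenerate on a dense set, and $W=0$ by Proposition
\ref{chern}. The manifold $M$ is then compact, simply connected and of constant holomorphic
sectional curvature $2$, and is therefore holomorphically isometric to the model.
\end{proof}

\end{document}
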